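\documentclass[12pt]{amsart}

\usepackage{amsmath,amsthm,amssymb}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{thm}{Theorem}
\renewcommand{\thethm}{\Alph{thm}}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}

\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{question}{Question}

\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\F}{\mathcal{F}}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\ex}{ex}

\begin{document}

\title[Free spaces and Euclidean embeddings]{Lipschitz free spaces and Euclidean embeddings of doubling spaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that a doubling metric space whose Lipschitz free space embeds isomorphically into $L^1$ admits a bi-Lipschitz embedding into a finite-dimensional Euclidean space. This contains the embedding theorems of Assouad for snowflakes, of Gupta, Krauthgamer, and Lee for doubling trees, and of David, Eriksson-Bique, and Vellis for quasiconformal trees. It also applies to every doubling space that embeds stochastically into trees. We deduce it from a necessary and sufficient condition for Euclidean embeddability that involves only almost geodesic chains. The same method shows that every Ahlfors $1$-regular space embeds into a Euclidean space, and that a free space over a doubling space embeds into $L^1$ as soon as it embeds into a Banach lattice of finite cotype.
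\end{abstract}

\maketitle

\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

A metric space $(X,d)$ is \emph{doubling} if there is a number $N$, its \emph{doubling constant}, such that $N$ balls of radius $r$ always suffice to cover a ball of radius $2r$. We call $X$ \emph{Euclidean} if it admits a bi-Lipschitz embedding into $\R^n$ for some finite $n$. Euclidean spaces are doubling, and it is an old problem to decide which doubling spaces are Euclidean. The spaces of Laakso \cite{Laakso} are not, although they embed into $L^1$ \cite{CK13}. By a recent example \cite{OpenAI}, even a doubling subset of Hilbert space need not be Euclidean.

Three positive results are our starting point. Assouad \cite{Assouad} proved that the snowflake $(X,d^\alpha)$, $0<\alpha<1$, of a doubling space is Euclidean. Gupta, Krauthgamer, and Lee \cite{GKL} proved the same for doubling tree metrics (see also \cite{LNP}). David, Eriksson-Bique, and Vellis \cite{DEV} extended this to quasiconformal trees. In this paper we show that all three are instances of one theorem, whose hypothesis concerns the linear structure of the space of Lipschitz functions on $X$.

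\subsection{Lipschitz Free Spaces and Euclidean Embeddings}
The \emph{Lipschitz free space} $\F(X)$ is the completion of the space of finitely supported signed measures $\mu$ on $X$ of total mass zero, under the norm
\[\|\mu\|:=\sup\Big\{\int\psi\,d\mu\ :\ \psi\colon X\to\R\text{ is $1$-Lipschitz}\Big\}.\]
See \cite[Chapter 3]{Weaver} for background. An embedding of $\F(X)$ into a Banach space always means a linear isomorphic embedding.

In each of the three cases above, $\F(X)$ embeds into an $L^1$-space. For snowflakes, see \cite[Theorem 8.49]{Weaver} and \cite{Gartland,AM}. For tree metrics this is due to Godard \cite{Godard}, and for quasiconformal trees to Freeman and Gartland \cite{FG}. Our main theorem says that this property alone forces a Euclidean embedding.

\begin{thm}\label{T:main}
Let $X$ be a doubling metric space. If $\F(X)$ embeds into an $L^1$-space, or more generally into a Banach lattice of finite cotype, then $X$ admits a bi-Lipschitz embedding into $\R^n$ for some $n$.
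\end{thm}

\noindent In the $L^1$ case, the dimension and the distortion depend only on the doubling constant of $X$ and on the distortion of the linear embedding. The converse is false, since $\F([0,1]^2)$ does not embed into $L^1$ \cite{NS}.

Theorem \ref{T:main} is proved in Section \ref{S:apps}. It implies that a doubling space which embeds stochastically into trees is Euclidean, and that every doubling subset of a hyperbolic group is Euclidean (Corollary \ref{C:trees}). Read in the other direction, it shows that the free space of a non-Euclidean doubling space never embeds into $L^1$. This covers the slit carpet \cite{DE} and the example in \cite{OpenAI}.

\subsection{A Criterion for Euclidean Embeddability}
A \emph{chain} from $a$ to $b$ is a finite sequence $\gamma=(x_0,\dots,x_m)$ with $x_0=a$, $x_m=b$, and consecutive points distinct. Its \emph{links} are the pairs $e=(x_{i-1},x_i)$. We write $x_e$ and $y_e$ for the first and second point of $e$, and $|e|:=d(x_e,y_e)$. The \emph{length} and \emph{excess} of $\gamma$ are
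\[\ell(\gamma):=\sum_e|e|,\qquad \ex(\gamma):=\ell(\gamma)-d(a,b).\]
A link $e$ is \emph{$\Lambda$-remote} from a set $Z$ if $\dist(x_e,Z)>\Lambda|e|$. We write $\ell_\Lambda(\gamma;Z)$ for the total length of the links of $\gamma$ that are $\Lambda$-remote from $Z$.

\begin{definition}\label{D:shadow}
Let $\eta>0$. A subset $Z$ of a metric space is an \emph{$\eta$-shadow} of the pair $(a,b)$ if $\ell_{10}(\gamma;Z)\leq d(a,b)/20$ for every chain $\gamma$ from $a$ to $b$ with $\ex(\gamma)\leq\eta\, d(a,b)$.
\end{definition}

Thus every almost geodesic chain spends about $95\%$ of its length near the shadow, where nearness is measured at the scale of its links.

\begin{thm}\label{T:criterion}
A doubling metric space $X$ is Euclidean if and only if there are $\eta>0$ and $n,L<\infty$ with the following property. In every finite subspace of $X$, every pair of points has an $\eta$-shadow that admits an $L$-bi-Lipschitz embedding into $\R^n$.
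\end{thm}

Necessity is trivial, since a space is a shadow of each of its pairs. For sufficiency, we place shadows in the Whitney balls of the complement of a set $Y_k$ to obtain a larger set $Y_{k+1}$. We then construct metrics $d_k\leq d$ that are comparable to $d$ on $Y_k$, but exponentially small in $j-k$ inside the Whitney balls of $Y_j$. This allows Assouad's summation argument to run with the index $k$ in place of the scale.

The sets $Y_k$ and the metrics $d_k$ are modeled on the diffuse sets and approximating metrics that Freeman and Gartland attach to a quasiarc \cite[Section 3]{FG}. The closest earlier criterion that we know is due to Seo \cite{Seo}, who glues an embedding of one closed set to embeddings of the Whitney cubes of its complement. Infima of discounted lengths of chains also appear in \cite{TW,AGPP}. Theorem \ref{T:criterion} follows from Theorem \ref{T:finite} in Section \ref{S:Euclid}.

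\subsection{Spaces with Few Geodesics}
The following property connects Theorems \ref{T:main} and \ref{T:criterion}. In a union, we identify a chain with its set of points.

\begin{definition}\label{D:few}
A metric space has \emph{few geodesics} if for every $\eps>0$ there are $M\geq2$ and $\eta>0$ such that any chains $\gamma_1,\dots,\gamma_M$ from a point $a$ to a point $b$, each of excess at most $\eta\,d(a,b)$, satisfy
\[\frac1M\sum_{m=1}^M\ell_2\Big(\gamma_m;\bigcup_{m'\neq m}\gamma_{m'}\Big)\leq\eps\, d(a,b).\]
\end{definition}

\begin{thm}\label{T:char}
For a doubling metric space $X$, the following are equivalent.
\begin{enumerate}
\item $\F(X)$ embeds into an $L^1$-space.
\item $\F(X)$ embeds into a Banach lattice of finite cotype.
\item $X$ is bi-Lipschitz equivalent to a space with few geodesics.
\end{enumerate}
\end{thm}

The implication (2)$\Rightarrow$(3) does not use doubling. It combines two familiar ideas: almost geodesics in $L^1$ are almost monotone \cite{CK10,LR}, and square-root cancellation obstructs embeddings of free spaces into $L^1$ \cite{NS,BGS}. A related qualitative result of Kania and K\k{a}kol \cite{KK} excludes such an embedding when $X$ contains the product of a Cantor set with a closed subset of $\R$ of positive measure.

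In Section \ref{S:shadows} we show that a space with few geodesics has shadows made of boundedly many subsets of lines. The argument, minimax followed by sampling, is adapted from the theory of stable committees \cite{JMW}.

Definition \ref{D:few} can also be checked directly. Recall that $X$ is \emph{Ahlfors $Q$-regular} if it carries a Borel measure giving each ball of radius $0<r\leq\diam X$ a mass comparable to $r^Q$.

\begin{thm}\label{T:regular}
Every Ahlfors $1$-regular metric space is Euclidean, and its free space embeds into an $L^1$-space.
\end{thm}

\noindent The exponent is sharp. For every $Q>1$ there is a non-Euclidean Ahlfors $Q$-regular space \cite{Laakso}. For $Q<1$, Ahlfors regular spaces are bi-Lipschitz equivalent to ultrametric spaces \cite[Chapter 15]{DS}, so Assouad's theorem applies to them.

\section{Preliminaries}

Balls are closed, Banach spaces are real, and $t_+:=\max\{t,0\}$. We use McShane's theorem to extend real-valued Lipschitz functions without increasing their constants.

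\subsection{Finite Subsets and Euclidean Sets}\label{SS:finite}
Let $L\geq1$. A metric space is \emph{$(n,L)$-Euclidean} if it carries $1$-Lipschitz functions $\phi_1,\dots,\phi_n$ with $\max_i|\phi_i(x)-\phi_i(y)|\geq d(x,y)/L$ for all $x,y$. A \emph{segment} is a $(1,2)$-Euclidean set.

By Tychonoff's theorem, $X$ is $(n,L)$-Euclidean if all its finite subsets are. Similarly, $\F(X)$ embeds into an $L^1$-space if the spaces $\F(F)$, with $F\subset X$ finite, embed into $\ell^1$ with bounded distortion. Indeed, they form a directed family of subspaces with dense union, and an ultraproduct of $L^1$-spaces is an $L^1$-space. We can therefore work mostly in finite spaces.

\begin{lemma}[Unions, cf.\ \cite{LP}]\label{L:union}
In a finite metric space, a union of $K$ sets that are each $(n,L)$-Euclidean is $(K(n+1),3L)$-Euclidean.
\end{lemma}

\begin{proof}
Extend the $Kn$ given functions, and add the distance functions to the $K$ sets. Let $x$ belong to one of the sets, say $Z$, and put $t:=\dist(y,Z)$. Then $\dist(\cdot,Z)$ separates $x$ and $y$ by $t$. One of the extended functions separates them by at least $(d(x,y)-t)/L-t\geq d(x,y)/L-2t$. One of these two numbers is at least $d(x,y)/(3L)$.
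\end{proof}

\begin{lemma}[Sums of Bumps]\label{L:bumps}
Suppose $d(x_i,x_j)\geq r_i+r_j$ for $i\neq j$, and let $\phi_i$ be $1$-Lipschitz functions with $|\phi_i|\leq(r_i-d(\cdot,x_i))_+$. Then $\sum_i\phi_i$ is $1$-Lipschitz.
\end{lemma}

\begin{proof}
At most one term is nonzero at each point. If $\phi_i(x)\neq0\neq\phi_j(y)$ with $i\neq j$, then $|\phi_i(x)|+|\phi_j(y)|\leq d(x_i,x_j)-d(x,x_i)-d(y,x_j)\leq d(x,y)$. Otherwise a single term accounts for the values at $x$ and $y$.
\end{proof}

\subsection{Chains}
Links are counted with multiplicity, and $|G|$ denotes the total length of a set $G$ of links.

\begin{lemma}[Links in Balls]\label{L:proj}
Let $G$ be a set of links of a chain $\gamma$. If each link in $G$ has both of its points in one of the balls $B(z_i,r_i)$, then $|G|\leq2\sum_ir_i+\ex(\gamma)$.
\end{lemma}

\begin{proof}
Let $\gamma$ run from $a$ to $b$. The intervals with endpoints $d(a,x_e)$ and $d(a,y_e)$ cover $[0,d(a,b)]$. Those with $e\in G$ lie in a set of measure at most $2\sum_ir_i$. The others have total length at most $\ell(\gamma)-|G|$.
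\end{proof}

A \emph{stretch} of a chain is a subchain of the form $(x_i,x_{i+1},\dots,x_j)$.

\begin{lemma}[Pruning]\label{L:prune}
Every chain $\gamma$ has non-overlapping stretches, of total length at most $2\ex(\gamma)$, such that the points left after deleting their interior terms form a segment.
\end{lemma}

\begin{proof}
Write $\gamma=(x_0,\dots,x_m)$. Let a step from $i$ to $j>i$ cost $d(x_i,x_j)$ if $j=i+1$, and $2d(x_i,x_j)$ otherwise. Choose a cheapest increasing sequence of indices from $0$ to $m$. The cost accumulated between two chosen indices $i<j$ lies between $d(x_i,x_j)$ and $2d(x_i,x_j)$. Hence half the accumulated cost is a function on the chosen points showing that they form a segment.

If a step from $i$ to $j\geq i+2$ skips a stretch of length $l$, then $2d(x_i,x_j)\leq l$ by minimality. Thus $l\leq2(l-d(x_i,x_j))$. The numbers $l-d(x_i,x_j)$ sum to at most $\ex(\gamma)$.
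\end{proof}

\subsection{Whitney Nets}\label{SS:Whitney}
Let $X$ be finite, $\emptyset\neq Y\subset X$, and $0<\sigma\leq1/100$. Put
\[s(x):=\dist(x,Y),\qquad s(x,y):=\max\{s(x),s(y)\}.\]
A pair of distinct points is \emph{deep} if $d(x,y)\leq s(x,y)/200$. Both points of a deep pair lie outside $Y$.

A \emph{$\sigma$-Whitney net} is a maximal set $W\subset X\setminus Y$ such that $d(w,w')>\sigma\min\{s(w),s(w')\}$ for distinct $w,w'\in W$. For each $x\notin Y$ the following hold.
\begin{itemize}
\item[(W1)] Some $w\in W$ satisfies $d(x,w)\leq\sigma\min\{s(x),s(w)\}$.
\item[(W2)] The number of $w\in W$ with $d(x,w)\leq R\min\{s(x),s(w)\}$ is bounded in terms of $R$, $\sigma$, and the doubling constant.
\end{itemize}
The first follows from maximality. For the second, such points lie in $B(x,Rs(x))$ and have $s(w)\geq s(x)/(R+1)$, so they are $\sigma s(x)/(R+1)$-separated.

\section{Geodesics and Embeddings into Banach Lattices}\label{S:lattice}

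In this section we verify Definition \ref{D:few} in two situations. Both rest on the following selection.

\begin{lemma}[Separated Links]\label{L:separated}
Given chains $\gamma_1,\dots,\gamma_M$, there are sets $G_m$ of links of $\gamma_m$ such that $d(x_e,x_{e'})\geq|e|+|e'|$ for distinct $e,e'\in\bigsqcup_mG_m$, and
\[\ell_2\Big(\gamma_m;\bigcup_{m'\neq m}\gamma_{m'}\Big)\leq6|G_m|+\ex(\gamma_m).\]
\end{lemma}

\begin{proof}
List the links of $\gamma_m$ that are $2$-remote from the other chains, longest first. Put a link into $G_m$ if it satisfies the required inequality with those already there. Every listed link then lies in $B(x_e,3|e|)$ for some $e\in G_m$, so Lemma \ref{L:proj} gives the estimate. Listed links of different chains satisfy $d(x_e,x_{e'})>2\max\{|e|,|e'|\}$ by remoteness.
\end{proof}

We recall two facts from \cite[Sections 1.d and 1.f]{LT}. A Banach lattice of finite cotype is $p$-concave for some $p<\infty$, and it has an equivalent lattice norm with $p$-concavity constant $1$. For this norm,
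\begin{equation}\label{E:monotone}
\|U\|^p+\|V-U\|^p\leq\|V\|^p\qquad(0\leq U\leq V).
\end{equation}
Moreover, there is $C_p$ such that, for independent uniform signs $\xi_m$,
\begin{equation}\label{E:Maurey}
\E\Big\|\sum_m\xi_mv_m\Big\|\leq C_p\Big\|\Big(\sum_m|v_m|^2\Big)^{1/2}\Big\|.
\end{equation}
In an $L^1$-space, both hold with $p=C_p=1$.

\begin{proposition}\label{P:lattice}
Let $X$ be any metric space, and let $E$ be a Banach lattice satisfying \eqref{E:monotone} and \eqref{E:Maurey}. Suppose $T\colon\F(X)\to E$ is linear and $\|\mu\|\leq\|T\mu\|\leq D\|\mu\|$. Then $X$ has few geodesics for the equivalent metric $d'(x,y):=\|T(\delta_x-\delta_y)\|$. The parameters depend only on $\eps$, $D$, $p$, and $C_p$.
\end{proposition}

\begin{proof}
All lengths are taken in $d'$. Let $\gamma_1,\dots,\gamma_M$ run from $a$ to $b$ with excess at most $\eta r$, where $r:=d'(a,b)$. Put
\[U:=|T(\delta_a-\delta_b)|,\qquad V_m:=\sum_{e\text{ in }\gamma_m}|T(\delta_{x_e}-\delta_{y_e})|.\]
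Then $U\leq V_m$, $\|U\|=r$, and $\|V_m\|\leq(1+\eta)r$. By \eqref{E:monotone}, $\|V_m-U\|\leq\omega r$, where $\omega:=((1+\eta)^p-1)^{1/p}$.

Take $G_m$ from Lemma \ref{L:separated}, and set $\mu_m:=\sum_{e\in G_m}(\delta_{x_e}-\delta_{y_e})$. For any signs $\xi_m$, Lemma \ref{L:bumps} shows that
\[\psi:=\sum_m\xi_m\sum_{e\in G_m}(|e|-d'(\cdot,x_e))_+\]
is $1$-Lipschitz for $d'$, hence $D$-Lipschitz for $d$. For $e\in G_m$ we have $\psi(x_e)=\xi_m|e|$ and $\psi(y_e)=0$. Therefore
\[\sum_m|G_m|=\int\psi\,d\Big(\sum_m\xi_m\mu_m\Big)\leq D\Big\|\sum_m\xi_mT\mu_m\Big\|.\]
On the other hand $|T\mu_m|\leq V_m$, so
\[\Big(\sum_m|T\mu_m|^2\Big)^{1/2}\leq\sqrt M\,U+\sum_m(V_m-U).\]
Averaging over the signs and using \eqref{E:Maurey} gives $\sum_m|G_m|\leq DC_p(\sqrt M+M\omega)r$. The average in Definition \ref{D:few} is thus at most $\big(6DC_p(M^{-1/2}+\omega)+\eta\big)r$. This is at most $\eps r$ for large $M$ and small $\eta$.
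\end{proof}

\begin{proposition}\label{P:regular}
Every Ahlfors $1$-regular space has few geodesics.
\end{proposition}

\begin{proof}
Let $C$ be the regularity constant. Let $\gamma_1,\dots,\gamma_M$ run from $a$ to $b$ with excess at most $\eta r$, where $r:=d(a,b)$ and $\eta\leq1$. For the links given by Lemma \ref{L:separated}, the balls $B(x_e,|e|/2)$ are disjoint and lie in $B(a,3r)$. Comparing masses gives $\sum_m|G_m|\leq6C^2r$. So the average in Definition \ref{D:few} is at most $(36C^2/M+\eta)r$.
\end{proof}

\section{Shadows in Spaces with Few Geodesics}\label{S:shadows}

Definition \ref{D:few} says that a typical member of a large family of almost geodesics stays near the other members. We need one bounded family near which every almost geodesic stays. Adding chains greedily does not suffice, because each new chain might follow the same route with shorter links.

\begin{proposition}\label{P:shadows}
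Suppose $X$ has few geodesics. Then there are $\eta>0$ and $K<\infty$ such that, in every finite subspace of $X$, every pair has an $\eta$-shadow that is a union of at most $K$ segments. These numbers depend only on the parameters in Definition \ref{D:few} for $\eps=1/100$.
\end{proposition}

\begin{proof}
Let $M$ and $\eta_0$ be those parameters. Choose an integer $J$, and then $0<\eta\leq\eta_0$, so that
\[112M2^{-J}\leq\tfrac1{100},\qquad(44JM+2)\eta\leq\tfrac1{50}.\]
We may assume that $X$ is finite and $d(a,b)=1$. Let $\Gamma$ be the finite set of chains from $a$ to $b$ with excess at most $\eta$. They have length at most $2$.

\emph{Step 1: a random family.} If $\gamma_1,\dots,\gamma_M$ are drawn independently from any one distribution on $\Gamma$, then by symmetry
\[\E\,\ell_2(\gamma_M;\gamma_1\cup\dots\cup\gamma_{M-1})\leq\tfrac1{100}.\]
The minimax theorem therefore gives a random $(M-1)$-tuple of chains in $\Gamma$, with union $S$, such that $\E\,\ell_2(\gamma;S)\leq1/100$ for every $\gamma\in\Gamma$.

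Call a link $e$ of a chain in $\Gamma$ \emph{popular} if $S$ meets $B(x_e,2|e|)$ with probability at least $1/2$. In each $\gamma\in\Gamma$, the unpopular links have total length at most $1/50$.

\emph{Step 2: sampling.} Let $\nu_S$ be the sum of $|e|(\delta_{x_e}+\delta_{y_e})$ over all links of the chains in the random tuple. Put $\nu:=\E\,\nu_S$, so that $\nu(X)\leq4M$.

If $z\in S$ and $r\leq2$, then $\nu_S(B(z,r))\geq r$. Indeed, consider a chain of the tuple through $z$. If it lies in the ball, it contributes at least $2$. Otherwise, follow it from $z$, in a suitable direction, until it first leaves the ball. The links traversed have total length greater than $r$, and each has a point in the ball. Consequently, with $B_e:=B(x_e,3|e|)$,
\begin{equation}\label{E:mass}
\nu(B_e)\geq|e|/2\qquad\text{for every popular }e.
\end{equation}

Let $S^*$ be the union of $J$ independent copies of $S$. For each $z$ that lies in $B_e$ for some popular $e$, fix a shortest such link $e(z)$. Call $z$ \emph{missed} if $S^*\cap B_{e(z)}=\emptyset$. This has probability at most $2^{-J}$. We fix an outcome for which the missed points have $\nu$-measure at most $4M2^{-J}$.

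Suppose $e$ is popular and $9$-remote from $S^*$. Every $z\in B_e$ is then missed, since $B_{e(z)}\subset B(x_e,9|e|)$. Select such links greedily, longest first, so that the balls $B_e$ are disjoint. By \eqref{E:mass}, the selected links have total length at most $8M2^{-J}$. Every popular link that is $9$-remote from $S^*$ lies in $B(x_e,7|e|)$ for a selected $e$. By Lemma \ref{L:proj}, such links have total length at most $112M2^{-J}+\eta$ in each $\gamma\in\Gamma$.

\emph{Step 3: pruning.} Apply Lemma \ref{L:prune} to each of the at most $JM$ chains forming $S^*$, and let $Z$ be the union of the resulting segments. The stretches involved have total length at most $2JM\eta$.

Suppose a link $e$ is $10$-remote from $Z$, but $d(x_e,z)\leq9|e|$ for some $z\in S^*$. Then $z$ lies in one of the stretches. Let $l$ be its length and $z_0\in Z$ its first point. From $10|e|<d(x_e,z_0)\leq9|e|+l$ we get $|e|<l$, so $e$ lies in $B(z_0,11l)$. By Lemma \ref{L:proj}, such links have total length at most $44JM\eta+\eta$ in each $\gamma\in\Gamma$.

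Adding the three bounds gives $\ell_{10}(\gamma;Z)\leq\frac1{50}+\frac1{100}+\frac1{50}=\frac1{20}$ for all $\gamma\in\Gamma$.
\end{proof}

\section{The Filtration}\label{S:filtration}

Throughout this section, $X$ is a finite metric space in which every pair $(a,b)$ has been assigned an $\eta$-shadow $Z_{a,b}$, where $0<\eta\leq1$. We take $Z_{a,a}=\{a\}$. Points outside $B(a,22d(a,b))$ play no role in Definition \ref{D:shadow}, so we discard them from $Z_{a,b}$. Put
\[A:=1+\frac1\eta,\qquad\sigma:=\frac1{20000A},\qquad\tau:=\frac1{2100A},\qquad q:=1-\tau.\]
If $\ex(\gamma)\geq\eta\,d(a,b)$, then $\ell(\gamma)\leq A\ex(\gamma)$. Hence every chain $\gamma$ from $a$ to $b$ satisfies
\begin{equation}\label{E:shadow}
\ell_{10}(\gamma;Z_{a,b})\leq\tfrac1{20}d(a,b)+A\ex(\gamma).
\end{equation}

\begin{definition}[The Filtration]
Let $Y_0$ be a single point. Given $Y_k\neq X$, write $s_k(x)$ and $s_k(x,y)$ for the quantities of Subsection \ref{SS:Whitney} with $Y=Y_k$, and call the corresponding deep pairs \emph{$k$-deep}. Choose a $\sigma$-Whitney net $W_k$, and set
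\[Y_{k+1}:=Y_k\cup\bigcup\{Z_{a,b}:a,b\in W_k,\ d(a,b)\leq s_k(a)/50\}.\]
Since $W_k\subset Y_{k+1}$, we reach $Y_{k_*}=X$ for some $k_*$. We put $s_{k_*}:=0$.
\end{definition}

By (W1),
\begin{equation}\label{E:shrink}
s_{k+1}\leq\sigma s_k.
\end{equation}
In particular, a $j$-deep pair is $k$-deep for all $k\leq j$.

\begin{lemma}[Local Structure]\label{L:local}
For $w\in W_k$, the set $Q_w:=Y_{k+1}\cap B(w,s_k(w)/2)$ is covered by at most $K_1$ shadows. Here $K_1$ depends only on $\eta$ and the doubling constant.
\end{lemma}

\begin{proof}
The set $Q_w$ is disjoint from $Y_k$. A shadow $Z_{a,b}$ used in the definition of $Y_{k+1}$ lies in $B(a,s_k(a)/2)$. If it meets $Q_w$, then $s_k(a)/s_k(w)\in[1/3,3]$ and $d(a,w)\leq2\min\{s_k(a),s_k(w)\}$. Also $d(a,b)\leq\min\{s_k(a),s_k(b)\}$. Now apply (W2) twice.
\end{proof}

The next proposition is the central step of the paper.

\begin{proposition}[Flat Metrics]\label{P:flat}
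There are metrics $d_k\leq d$ on $X$, for $0\leq k\leq k_*$, such that
\begin{enumerate}
\item\label{item:flat1} $d_k(x,y)\geq\frac12d(x,y)$ whenever $y\in Y_k$, and
\item\label{item:flat2} $d_k(x,y)\leq q^{j-k+1}d(x,y)$ whenever $(x,y)$ is $j$-deep and $k\leq j+1$.
\end{enumerate}
\end{proposition}

\begin{proof}
Set $d_{k_*}:=d$. For $k<k_*$, let a link $(x,y)$ cost $q\,d_{k+1}(x,y)$ if it is $k$-deep, and $d(x,y)$ otherwise. Let $d_k(x,y)$ be the least cost of a chain from $x$ to $y$. Then $d_k\leq d$, and \eqref{item:flat2} is immediate. We prove \eqref{item:flat1} by downward induction, together with the statement
\begin{equation}\tag{$P_k$}
d_{k+1}(x,y)\geq d(x,y)-\tau s_k(x,y)\quad\text{for all $k$-deep pairs }(x,y).
\end{equation}
Both \eqref{item:flat1} for $k_*$ and $(P_{k_*-1})$ are trivial. Assume $(P_k)$. Since $d_{k+1}\leq d$, every $k$-deep pair satisfies
\begin{equation}\label{E:deep}
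q\,d_{k+1}(x,y)\geq d(x,y)-2\tau s_k(x,y).
\end{equation}

Fix $x\neq y$ and a cheapest chain from $x$ to $y$. It has no repeated points. We cut it into consecutive blocks. A block starting at $u$ ends at the first later point $v$ with $d(u,v)>s_k(u)/200$, or at $v=y$ if there is none. Let $v'$ be the point preceding $v$.

Every link costs at least $q$ times its $d_{k+1}$-length. So the part of the block from $u$ to $v'$ costs at least $q\,d_{k+1}(u,v')$. Either $v'=u$, or $(u,v')$ is $k$-deep with $s_k(u,v')\leq\frac54s_k(u)$. The last link either costs $d(v',v)$, or is $k$-deep with $s_k(v',v)\leq\frac{201}{199}s_k(u)\leq\frac54s_k(u)$. By \eqref{E:deep}, the block costs at least $d(u,v)-5\tau s_k(u)$.

Let $\gamma$ be the chain whose links are the pairs $(u,v)$. If $d(u,v)\leq s_k(u)/200$, then the block is the last one and $s_k(u)\leq2s_k(y)$. Otherwise $s_k(u)\leq200\,d(u,v)$. This improves to $s_k(u)\leq10\,d(u,v)$ unless the link is $10$-remote from $Y_k$. Summing over the blocks,
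\begin{equation}\label{E:blocks}
d_k(x,y)\geq\ell(\gamma)-5\tau\big[200\,\ell_{10}(\gamma;Y_k)+10\,\ell(\gamma)+2s_k(y)\big].
\end{equation}
If $y\in Y_k$, the bracket is at most $210\,\ell(\gamma)$. Since $1050\tau\leq1/2$, this proves \eqref{item:flat1} for $k$.

Now suppose that $k\geq1$ and that $(x,y)$ is $(k-1)$-deep. Put $s:=s_{k-1}(x,y)$. By (W1), there are $a,b\in W_{k-1}$ within $\sigma s$ of $x$ and $y$, respectively. Then $d(a,b)\leq s/100\leq s_{k-1}(a)/50$, so $Z_{a,b}\subset Y_k$. Extending $\gamma$ to a chain from $a$ to $b$ increases its excess by at most $4\sigma s$. Hence \eqref{E:shadow} gives
\[\ell_{10}(\gamma;Y_k)\leq\frac{s}{2000}+A\ex(\gamma)+4A\sigma s.\]
We also have $\ell(\gamma)\leq s/200+\ex(\gamma)$ and $s_k(y)\leq\sigma s$. The bracket in \eqref{E:blocks} is therefore at most
\[\big(\tfrac1{10}+800A\sigma+\tfrac1{20}+2\sigma\big)s+210A\ex(\gamma)\leq\tfrac15s+210A\ex(\gamma).\]
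It follows that $d_k(x,y)\geq d(x,y)+\frac12\ex(\gamma)-\tau s$. This proves $(P_{k-1})$.
\end{proof}

\begin{definition}[Adapted Maps]
A map $u$ from $X$ to a Banach space is \emph{$C$-adapted to level $i$} if it is $C$-Lipschitz, vanishes on $Y_i$, and satisfies $\|u(x)-u(y)\|\leq Cq^{j-i}d(x,y)$ for all $j\geq i$ and all $j$-deep pairs $(x,y)$.
\end{definition}

\begin{lemma}[Decay]\label{L:decay}
Let $0<\kappa\leq1/2$ and $x\neq y$. Let $k$ be the last index with $s_k(x,y)\geq\kappa\,d(x,y)$. If $u$ is $C$-adapted to level $i$, then
\[\|u(x)-u(y)\|\leq C'q^{|i-k|}d(x,y),\]
where $C'$ depends only on $C$, $\kappa$, and $\eta$.
\end{lemma}

\begin{proof}
The index exists because $s_0(x,y)\geq d(x,y)/2$, and $k<k_*$. If $i>k$, then \eqref{E:shrink} gives
\[\|u(x)-u(y)\|\leq2Cs_i(x,y)\leq2C\sigma^{i-k-1}d(x,y),\]
and $\sigma\leq q$. Next fix $m\geq1$ with $\sigma^m\leq\kappa/200$. If $i\leq k-m$, then $(x,y)$ is $(k-m)$-deep by \eqref{E:shrink}, which gives the bound $Cq^{k-m-i}d(x,y)$. For the remaining $i$ we use the Lipschitz bound. Thus $C'=2Cq^{-m}$ works.
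\end{proof}

\section{Bi-Lipschitz Embeddings into Euclidean Space}\label{S:Euclid}

By Subsection \ref{SS:finite}, the following statement implies Theorem \ref{T:criterion}.

\begin{theorem}\label{T:finite}
Let $X$ be a finite metric space in which every pair has an $(n,L)$-Euclidean $\eta$-shadow. Then $X$ is $(n',L')$-Euclidean, where $n'$ and $L'$ depend only on $n$, $L$, $\eta$, and the doubling constant.
\end{theorem}

\begin{proof}
We may assume $\eta\leq1$ and use the filtration of Section \ref{S:filtration}. All constants below depend only on the stated data. Put $\kappa:=1/(36L)$.

\emph{Step 1: one map for each level.} Fix $k<k_*$. For $w\in W_k$ let
\[r_w:=s_k(w)/10,\qquad\beta_w:=(r_w-d(\cdot,w))_+.\]
By Lemmas \ref{L:local} and \ref{L:union}, the set $Q_w$ is $(n_1,3L)$-Euclidean with $n_1:=K_1(n+1)$. Extend its $n_1$ functions to $X$, normalize them to vanish at $w$, and truncate them between $-\beta_w$ and $\beta_w$. The truncation changes nothing on $B(w,r_w/2)$. Call the results $\phi_{w,1},\dots,\phi_{w,n_1}$, and put $\phi_{w,0}:=\beta_w$.

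By (W2) and greedy coloring, $W_k$ splits into a bounded number of classes such that distinct points of one class satisfy
\begin{equation}\label{E:color}
d(w,w')>\frac8\kappa\min\{s_k(w),s_k(w')\}.
\end{equation}
We use the same number of classes for each $k$, allowing empty ones. Inequality \eqref{E:color} forces $d(w,w')\geq r_w+r_{w'}$, since otherwise $d(w,w')<\frac14\min\{s_k(w),s_k(w')\}$.

For each class and each $0\leq t\leq n_1$, sum the functions $\phi_{w,t}$ over the class. By Lemma \ref{L:bumps}, these sums are the coordinates of a $1$-Lipschitz map $h_k\colon X\to\ell^\infty_{n_2}$ that vanishes on $Y_k$. By Proposition \ref{P:flat}\eqref{item:flat1}, its restriction to $Y_{k+1}$ is $2$-Lipschitz for $d_{k+1}$. Extend this restriction coordinatewise to a map $H_k\colon X\to\ell^\infty_{n_2}$ that is $2$-Lipschitz for $d_{k+1}$. By Proposition \ref{P:flat}\eqref{item:flat2}, $H_k$ is $2$-adapted to level $k$.

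\emph{Step 2: separation.} Let $x\neq y$, and let $k$ be the last index with $s:=s_k(x,y)\geq\kappa\,d(x,y)$. We claim that
\begin{equation}\label{E:separate}
\|H_k(x)-H_k(y)\|\geq\frac\kappa{25}\,d(x,y).
\end{equation}
Say $s_k(x)=s$, and choose $w\in W_k$ with $d(x,w)\leq\sigma s$. Then $r_w\geq(1-\sigma)s/10$. Let $x',y'\in Y_{k+1}$ be nearest points to $x,y$. They lie within distance
\[s':=s_{k+1}(x,y)\leq\min\{\kappa\,d(x,y),\sigma s\}\]
of $x$ and $y$, respectively. Thus $d(x',w)\leq2\sigma s\leq r_w/2$, and
\[\|H_k(x)-H_k(y)\|\geq\|h_k(x')-h_k(y')\|-4s'.\]
If $y'\in B(w,r_w/2)$, the right side is at least
\[\frac{d(x',y')}{3L}-4s'\geq\frac{d(x,y)}{3L}-6s'\geq6\kappa\,d(x,y).\]

Suppose instead that $y'\notin B(w,r_w/2)$. Let $h$ be the coordinate of $h_k$ obtained by summing the functions $\beta_{w'}$ over the class of $w$. Then $h(x')\geq r_w-2\sigma s$. We check that $h(y')\leq r_w/2$. If not, then $\beta_{w'}(y')>r_w/2$ for some $w'\neq w$ in the class. This gives $\min\{s_k(w),s_k(w')\}\geq s_k(w)/2\geq s/4$. It also gives $s_k(w')\leq\frac{10}9s_k(y')\leq2s$, so
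\[d(w,w')\leq2\sigma s+d(x,y)+r_{w'}\leq2s/\kappa.\]
These inequalities contradict \eqref{E:color}. Hence $\|H_k(x)-H_k(y)\|\geq r_w/2-6\sigma s\geq s/25$, which proves \eqref{E:separate}.

\emph{Step 3: summation.} Let $C'$ be given by Lemma \ref{L:decay} for $C=2$. Choose an integer $I$ with $2C'q^I/(1-q)\leq\kappa/50$. For $0\leq l<I$, put
\[F_l:=\sum_{i\equiv l\ (\mathrm{mod}\ I)}H_i.\]
By Lemma \ref{L:decay}, each $F_l$ is $2C'/(1-q)$-Lipschitz. Given $x,y,k$ as in Step 2, take $l\equiv k$. The terms with $i\neq k$ contribute at most $\kappa\,d(x,y)/50$ to $\|F_l(x)-F_l(y)\|$. By \eqref{E:separate}, this norm is at least $\kappa\,d(x,y)/50$. After rescaling, the $In_2$ coordinates of $(F_0,\dots,F_{I-1})$ are the required functions.
\end{proof}

\section{Linear Embeddings into $L^1$}\label{S:L1}

We now use the same filtration to embed the free space. This section is not needed for Theorems \ref{T:main} and \ref{T:criterion}. The letter $C$ denotes constants that may change from line to line.

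Let $X,Y,s,\sigma,W$ be as in Subsection \ref{SS:Whitney}. Let $\rho\leq d$ be a metric with $\rho(w,\cdot)\geq\frac12d(w,\cdot)$ for all $w\in W$. Put $b_w:=(s(w)/10-2\rho(\cdot,w))_+$. Define $\theta_w:=b_w/\sum_{w'}b_{w'}$ outside $Y$, and $\theta_w:=0$ on $Y$. Choose nearest points $z_w\in Y$ to the points $w$. For a map $f$ from $Y$ to a Banach space, its \emph{Whitney extension} is
\[Sf:=f\ \text{ on }Y,\qquad Sf:=\sum_w\theta_wf(z_w)\ \text{ on }X\setminus Y.\]

\begin{lemma}[Whitney Extension]\label{L:Whitney}
Each $\theta_w$ is supported in $B(w,s(w)/10)$, and $Sf(x)$ is a convex combination of values of $f$ on $B(x,2s(x))$. Moreover, the following hold with $C$ depending only on $\sigma$ and the doubling constant.
\begin{enumerate}
\item\label{item:W1} If $f$ is $1$-Lipschitz, then $Sf$ is $C$-Lipschitz, and $\|Sf(x)-Sf(y)\|\leq C\rho(x,y)$ for deep pairs.
\item\label{item:W2} Let $f_w$ be $1$-Lipschitz maps from $X$ to Banach spaces with $\|f_w(w)\|\leq s(w)$. Then $u:=(\theta_wf_w)_{w\in W}$ is a $C$-Lipschitz map into their $\ell^1$-sum, and deep pairs satisfy
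\[\|u(x)-u(y)\|\leq C\rho(x,y)+\max_w\|f_w(x)-f_w(y)\|.\]
\end{enumerate}
\end{lemma}

\begin{proof}
The first sentence follows from $2\rho(w,\cdot)\geq d(w,\cdot)$. For $x\notin Y$, (W1) gives $\sum_wb_w(x)\geq s(x)/20$, and (W2) bounds the number of nonzero terms. Hence
\begin{equation}\label{E:unity}
\sum_w|\theta_w(x)-\theta_w(y)|\leq C\,\frac{\rho(x,y)}{s(x,y)}\qquad(x,y\notin Y).
\end{equation}
We always have $\|Sf(x)-Sf(y)\|\leq d(x,y)+4s(x,y)$ and $\|u(x)\|\leq2s(x)$. This gives the Lipschitz bounds for pairs that are not deep.

For a deep pair, normalize $f$ to vanish at a point of $Y$ nearest to $x$. Whenever $\theta_w(x)+\theta_w(y)>0$, both $\|f(z_w)\|$ and $\|f_w(x)\|$ are at most $4s(x,y)$. The remaining estimates follow from \eqref{E:unity} and the product rule.
\end{proof}

Call a map $u\colon X\to\ell^1$ \emph{spanning} if every $1$-Lipschitz function on $X$ equals $\langle g,u(\cdot)\rangle$ plus a constant, for some $g$ with $\|g\|_\infty\leq1$. If $u$ is spanning and $C$-Lipschitz, then $\mu\mapsto\int u\,d\mu$ embeds $\F(X)$ into $\ell^1$ with distortion at most $C$.

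\begin{lemma}[Unions of Segments]\label{L:segments}
A finite union of $K$ finite segments has a $C$-Lipschitz spanning map, where $C$ depends only on $K$ and the doubling constant.
\end{lemma}

\begin{proof}
Let $t$ be the function defining a finite segment, with values $t_0<\dots<t_m$. Then $x\mapsto\big(2(t_i-t_{i-1})1_{\{t(x)\geq t_i\}}\big)_i$ is spanning and $2$-Lipschitz.

By induction, it suffices to treat a space $X=P\cup Q$, where $P$ and $Q$ have $C$-Lipschitz spanning maps $u_P$ and $u_Q$. Let $S_P$ and $S_Q$ be the Whitney extensions with $\rho=d$ and $\sigma=1/100$. Let $W,s,\theta_w,z_w$ refer to $Q$. Given a $1$-Lipschitz $\psi$, the function $\phi:=\psi-S_P\psi$ is $C$-Lipschitz and vanishes on $P$. Checking on $Q$ and on $P\setminus Q$ shows that
\[\psi=S_P\psi+S_Q\phi-\sum_w\phi(z_w)\theta_w.\]
Here $|\phi(z_w)|\leq Cs(w)$, since $w\in P$. So a bounded multiple of $\big(S_Pu_P,\,S_Qu_Q,\,(s(w)\theta_w)_w\big)$ is spanning. It is $C$-Lipschitz by Lemma \ref{L:Whitney}.
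\end{proof}

\begin{theorem}\label{T:L1}
Let $X$ be a finite metric space in which every pair has an $\eta$-shadow that is a union of at most $K$ segments. Then $\F(X)$ embeds into $\ell^1$, with distortion depending only on $K$, $\eta$, and the doubling constant.
\end{theorem}

\begin{proof}
Use the filtration of Section \ref{S:filtration}. For $k<k_*$, let $S_k$ be the Whitney extension from $Y_k$ defined by $W_k$ and $\rho=d_{k+1}$. This choice of $\rho$ is admissible by Proposition \ref{P:flat}\eqref{item:flat1}. Let $S_{k_*}$ be the identity.

For $w\in W_k$, Lemmas \ref{L:local} and \ref{L:segments} give a $C$-Lipschitz spanning map on $Q_w$ that vanishes at $w$. Extend it to a $C$-Lipschitz map $v_w$ on $Y_{k+1}$ by Lemma \ref{L:Whitney}. Put
\[u_k:=\big(s_k(w)\theta_w,\ \theta_wS_{k+1}v_w\big)_{w\in W_k}.\]
By Lemma \ref{L:Whitney}, this $\ell^1$-valued map is $C$-Lipschitz and vanishes on $Y_k$. On $(k+1)$-deep pairs its increments are at most $C(d_{k+1}+d_{k+2})$. By Proposition \ref{P:flat}\eqref{item:flat2}, it is $C$-adapted to level $k$. Lemma \ref{L:decay} now shows that $u:=(u_k)_{k<k_*}$ is $C$-Lipschitz into the $\ell^1$-sum.

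It remains to see that $u$ is spanning. Let $\psi$ be $1$-Lipschitz. Then $S_0\psi$ is constant, $S_{k_*}\psi=\psi$, and
\[S_{k+1}\psi-S_k\psi=\sum_{w\in W_k}\big(\psi(w)-\psi(z_w)\big)\theta_w+\sum_{w\in W_k}\theta_w\big(S_{k+1}\psi-\psi(w)\big).\]
In the first sum, $|\psi(w)-\psi(z_w)|\leq s_k(w)$. For the second, write $\psi-\psi(w)=\langle g_w,v_w\rangle$ on $Q_w$, with $\|g_w\|_\infty\leq1$. By \eqref{E:shrink}, the operator $S_{k+1}$ uses only values on $Q_w$ at points where $\theta_w>0$. So the term indexed by $w$ equals $\langle g_w,\theta_wS_{k+1}v_w\rangle$. Summing over $k$ completes the proof.
\end{proof}

\section{Applications}\label{S:apps}

\begin{theorem}\label{T:few}
If $X$ is doubling and has few geodesics, then $X$ is Euclidean and $\F(X)$ embeds into an $L^1$-space.
\end{theorem}

\begin{proof}
The finite subspaces of $X$ are uniformly doubling. By Proposition \ref{P:shadows}, their pairs have $\eta$-shadows that are unions of at most $K$ segments, with $\eta$ and $K$ fixed. These shadows are $(2K,6)$-Euclidean by Lemma \ref{L:union}. Apply Theorems \ref{T:finite} and \ref{T:L1}, and pass to $X$ as in Subsection \ref{SS:finite}.
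\end{proof}

\begin{proof}[Proof of Theorems \ref{T:main}, \ref{T:char}, and \ref{T:regular}]
In Theorem \ref{T:char}, (1)$\Rightarrow$(2) holds because $L^1$-spaces have cotype $2$, and (2)$\Rightarrow$(3) is Proposition \ref{P:lattice}. A bi-Lipschitz change of metric preserves the doubling property, Euclidean embeddability, and the isomorphism type of the free space. Hence Theorem \ref{T:few} gives both (3)$\Rightarrow$(1) and Theorem \ref{T:main}. Ahlfors regular spaces are doubling, so Theorem \ref{T:regular} follows from Proposition \ref{P:regular} and Theorem \ref{T:few}.
\end{proof}

A space $X$ \emph{embeds stochastically into trees} with distortion $D$ if each finite subset carries a random tree metric $d_T\geq d$ with $\E\,d_T\leq Dd$.

\begin{corollary}\label{C:trees}
A doubling space that embeds stochastically into trees with distortion $D$ is Euclidean, with dimension and distortion depending only on $D$ and the doubling constant. Every doubling subset of a finitely generated hyperbolic group is Euclidean.
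\end{corollary}

\begin{proof}
Let $\|\mu\|_T$ be the free space norm for $d_T$. It is the norm of a subspace of $\ell^1$ \cite{Godard}, and $\|\mu\|\leq\E\|\mu\|_T\leq D\|\mu\|$. So $\F(X)$ embeds into an $L^1$-space with distortion at most $D$, and Theorem \ref{T:main} applies. For the second statement, the free space of an infinite finitely generated hyperbolic group is isomorphic to $\ell^1$ \cite{Gartland}.
\end{proof}

\section{Open Questions}

Without the doubling assumption we obtain only the necessary condition of Proposition \ref{P:lattice}. The general problem of characterizing free spaces that embed into $L^1$, discussed in \cite{FG}, is not settled here.

\begin{question}
Are conditions (1) and (2) of Theorem \ref{T:char} equivalent for every metric space?
\end{question}

For snowflakes, Naor and Neiman \cite{NN} showed that the target dimension can stay bounded as the exponent tends to $1$. Our proof does not give the analogous improvement.

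\begin{question}
Can the dimension in Theorem \ref{T:main} be bounded in terms of the doubling constant alone?
\end{question}

Finally, Theorem \ref{T:main} shows that the spaces it covers have finite Lipschitz dimension in the sense of \cite{CK13}. For quasiconformal trees, the exact value is $1$ \cite{FG}.

\begin{question}
If $X$ is doubling and $\F(X)$ embeds into an $L^1$-space, is the Lipschitz dimension of $X$ equal to its Nagata dimension?
\end{question}

\end{document}
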